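\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Solvability of Abreu's Equation]
{Boundary Estimates and Solvability\\ for the $n$-dimensional Abreu's Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Abreu's equation on an arbitrary $n$-dimensional polytope is solvable if and only if uniform $K$-stability holds, and we estimate the solution up to all simple boundary points. We also show that the uniformity cannot be dropped: for every $n\ge3$, there is a $K$-polystable polarized toric $n$-manifold with no K\"ahler metric of constant scalar curvature.
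\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence and the boundary behavior of convex solutions of
\begin{equation}\label{abreu}
\sum_{i,j=1}^n\frac{\partial^2u^{ij}}{\partial\xi_i\partial\xi_j}=-A
\end{equation}
on a bounded convex polytope in $\R^n$, where $(u^{ij})=(u_{ij})^{-1}$ and $A$ is prescribed. By the work of Guillemin \cite{Gu} and Abreu \cite{Ab1}, solutions with suitable boundary behavior on a Delzant polytope are toric K\"ahler metrics of scalar curvature $A$.

Donaldson \cite{D1} defined $K$-stability for polytopes and conjectured that it characterizes the toric manifolds with K\"ahler metrics of constant scalar curvature (cscK metrics). He proved this for $n=2$ in \cite{D2,D3,D4}, where he also posed the problem for general polytopes and introduced what is now called uniform $K$-stability. Chen, Li and Sheng \cite{CLS} showed that the uniform condition is necessary. Under this condition, Chen, Han, Li and Sheng \cite{CHLS} obtained interior estimates for solutions on $n$-dimensional polytopes. They left open whether solutions exist.

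For Delzant polytopes, existence under the uniform condition is now known as a consequence of the estimates of Chen and Cheng \cite{CC}; see \cite{He,Hi,Li,LLS}. Singular cscK metrics on klt varieties were constructed under a coercivity assumption by Pan and T\^o \cite{PT}, using \cite{BJT}, and by Y. Liu \cite{YL}. These results do not cover general polytopes. An irrational polytope defines no variety, and a rational one need not define a $\mathbb Q$-Gorenstein variety.

Concerning the uniformity, J. Liu \cite{JL} recently disproved the Yau--Tian--Donaldson conjecture by a $K$-polystable fivefold, ruled over a product of curves of high genus. That example is not toric, and to our knowledge Donaldson's toric conjecture has remained open for all $n\ge3$.

We address both questions. To state the results, let
$$\Delta=\{\delta_k>0,\ k=1,\dots,K\},\qquad \delta_k(\xi)=\nu_k\cdot\xi+c_k,$$
be a bounded polytope, with one affine function $\delta_k$ for each facet. Let $d\mu$ be the Lebesgue measure, and let $d\sigma$ be $|\nu_k|^{-1}$ times the area on the $k$-th facet. Set
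$$v=\sum_k\delta_k\log\delta_k,\qquad \|\phi\|_b=\int_{\partial\Delta}|\phi|\,d\sigma,\qquad
\mc L_A(\phi)=\int_{\partial\Delta}\phi\,d\sigma-\int_\Delta A\phi\,d\mu .$$
Let $\mc C$ be the class of convex functions continuous on $\bar\Delta$ and smooth in $\Delta$. We assume $0\in\Delta$ and call $\phi$ \emph{normalized} if $\phi\ge\phi(0)=0$.

A point $p\in\bar\Delta$ is \emph{simple} if the $\nu_k$ with $\delta_k(p)=0$ are linearly independent, and $\Delta$ is simple if all such points are. A function $u\in\mc C$ with $(u_{ij})>0$ satisfies \emph{Guillemin's conditions} at a simple point $p$ if, near $p$, the function $u-v$ is smooth up to the boundary and $\det(u_{ij})/\det(v_{ij})$ lies between two positive constants. For simple $\Delta$, we write $\mc S$ for the class of $u$ satisfying these conditions on all of $\bar\Delta$.

\begin{defn}
(1) $(\Delta,A)$ is \emph{uniformly $K$-stable} if $\mc L_A$ vanishes on affine functions and, for some $\lambda\in(0,1)$,
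\begin{equation}\label{stab}
\mc L_A(\phi)\ge\lambda\|\phi\|_b\quad\text{for all normalized }\phi\in\mc C.
\end{equation}

(2) A rational pair $(\Delta,A)$ is \emph{$K$-stable} if $\mc L_A$ vanishes on affine functions and is positive on all other rational piecewise linear convex functions.

(3) A function $u\in\mc C$ with $(u_{ij})>0$ is a \emph{variational solution} if
\begin{equation}\label{var}
\int_\Delta u^{ij}\phi_{ij}\,d\mu\le\mc L_A(\phi)\quad\text{for all }\phi\in\mc C,\text{ with equality for }\phi=u.
\end{equation}
\end{defn}

Testing \eqref{var} with compactly supported perturbations of $u$ gives \eqref{abreu}. Every solution in $\mc S$ is a variational solution (see Section \ref{S2}), so \eqref{var} is a form of the boundary conditions that makes sense on any polytope. Our main result is the following.

\begin{theorem}\label{main}
Let $\Delta\subset\R^n$ be any bounded polytope and $A\in C^\infty(\bar\Delta)$. Then \eqref{abreu} has a variational solution if and only if $(\Delta,A)$ is uniformly $K$-stable. The normalized solution $u$ is unique. For any $\alpha\in(0,1)$, any $l\ge0$ and any compact set $\Omega\subset\bar\Delta$ of simple points,
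\begin{equation}\label{est}
\|u\|_{C^\alpha(\bar\Delta)}+\|u-v\|_{C^l(\Omega)}+\sup_\Omega\Big|\log\frac{\det(u_{ij})}{\det(v_{ij})}\Big|\le C,
\end{equation}
where $C$ depends only on the $\delta_k$, on $\lambda,\alpha,l,\Omega$, and on bounds for finitely many derivatives of $A$. In particular, if $\Delta$ is simple, then $u\in\mc S$ and we may take $\Omega=\bar\Delta$.
\end{theorem}

No rationality is assumed. At points that are not simple, which lie in codimension at least three, we assert only H\"older continuity.

One would like to replace uniform $K$-stability by $K$-stability in Theorem \ref{main}. This is impossible, even in the setting of Donaldson's conjecture.

\begin{theorem}\label{counter}
For every $n\ge3$, there are a Delzant lattice polytope $\Delta\subset\R^n$, with primitive normals $\nu_k$, and a constant $A$ such that:
\begin{enumerate}
\item $(\Delta,A)$ is $K$-stable but not uniformly $K$-stable;
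\item the associated polarized toric manifold $(X,L)$ has no cscK metric in $c_1(L)$;
\item $(X,L)$ is $K$-polystable with respect to all normal ample test configurations, equivariant or not.
\end{enumerate}
\end{theorem}

Thus Donaldson's conjecture holds exactly for $n\le2$, and the Yau--Tian--Donaldson conjecture already fails for toric threefolds. In our example $\mc L_A$ vanishes on a piecewise linear function with an irrational crease. We do not decide the variant in which real coefficients are allowed in the definition of $K$-stability.

The new step in Theorem \ref{main} is a sharp two-sided bound for the determinant, which stays uniform when simple polytopes degenerate. As in \cite{CHLS}, we work with Legendre transforms. The second order estimates then adapt computations of Chen and Cheng \cite{CC} to a noncompact chart. In Theorem \ref{counter}, the obstruction is an irrational double root. This mechanism is due to Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT} and is also used in \cite{JL}. In place of curves of high genus we use facets of small measure, in the spirit of the unstable surfaces in \cite{D1}. The difficulty is to keep the double root exactly while making the polytope Delzant and rational.

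Section \ref{S2} contains preliminaries. We estimate the determinant in Section \ref{S3} and the Hessian in Section \ref{S4}, and we prove Theorem \ref{main} in Section \ref{S5}. Sections \ref{S6} and \ref{S7} prove Theorem \ref{counter}.

\section{Preliminaries}\label{S2}

In the next two lemmas, $A$ is only assumed bounded, and $\sigma$ may be any measure whose density with respect to area lies between two positive constants.

A normalized continuous convex function $\phi$ is a uniform limit of normalized convex functions in $C^\infty(\bar\Delta)$: dilate, pass to $(\phi-\ve)_+$, and mollify. So \eqref{stab} can be tested on either class. Since $\phi$ is nondecreasing along rays from $0$,
\begin{equation}\label{collar}
\int_{\Delta\setminus s\Delta}\phi\,d\mu\le C(1-s)\|\phi\|_b\qquad(0\le s<1).
\end{equation}
Hence a normalized sequence with $\|\phi_j\|_b=1$ has a subsequence converging locally uniformly and in $L^1$.

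\begin{lemma}\label{crit}
Let $(H^{ij})$ be locally uniformly positive definite in $\Delta$. If $\mc L_A(\phi)\ge\int_\Delta H^{ij}\phi_{ij}\,d\mu$ for all convex $\phi\in C^\infty(\bar\Delta)$, then $(\Delta,A)$ is uniformly $K$-stable.
\end{lemma}

\begin{proof}
Clearly $\mc L_A$ vanishes on affine functions. Suppose that $\phi_j$ is smooth and normalized, $\|\phi_j\|_b=1$ and $\mc L_A(\phi_j)\to0$. Then $D^2\phi_j\to0$ in $L^1_{\rm loc}$. So every limit of $\phi_j$ is affine and normalized, hence zero. This gives $\mc L_A(\phi_j)\to1$, a contradiction.
\end{proof}

\begin{lemma}\label{open}
Let polytopes $\Delta_j$ converge to $\Delta$ in the Hausdorff distance. Let $\sigma_j\to\sigma$ weakly, with uniform upper and lower density bounds, and let $A_j\to A$ boundedly and locally uniformly. Assume that the corresponding functionals $\mc L_j$ vanish on affine functions. If $\mc L_A$ satisfies \eqref{stab}, then $\mc L_j$ satisfies \eqref{stab} with $\lambda/2$ for large $j$.
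\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are normalized $\phi_j$ with $\int\phi_j\,d\sigma_j=1$ and $\int A_j\phi_j\,d\mu>1-\lambda/2$. By \eqref{collar}, we may assume that $\phi_j\to\phi$ locally uniformly, and then $\int A\phi\,d\mu\ge1-\lambda/2$. For $s<1$, the function $\phi_s(\xi)=\phi(s\xi)$ satisfies
$$\|\phi_s\|_b=\lim\int\phi_j(s\xi)\,d\sigma_j\le1.$$
So \eqref{stab} gives $\int A\phi_s\,d\mu\le1-\lambda$. Letting $s\to1$, we reach a contradiction.
\end{proof}

Now let $\Delta$ be simple and let $u\in\mc S$ solve \eqref{abreu}. We recall some standard facts from \cite{Ab2,D1,D3}, which are local and do not involve the lattice. The matrix $(u^{ij})$ is smooth on $\bar\Delta$ and annihilates $\nu_k$ on the $k$-th facet. Moreover,
\begin{equation}\label{parts}
\int_\Delta u^{ij}\phi_{ij}\,d\mu=\mc L_A(\phi)\quad\text{for }\phi\in C^\infty(\bar\Delta)\text{ and for }\phi=u .
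\end{equation}
Dilation and Fatou's lemma then give \eqref{var}.

The map $x=\nabla u$ is a diffeomorphism of $\Delta$ onto $\R^n$. Set
$$f(x)=x\cdot\xi-u,\qquad w=\det(f_{ij}),\qquad \mc P=f^{ij}\partial_{x_i}\partial_{x_j}.$$
Then $d\mu=w\,dx$, and \eqref{abreu} becomes $\mc P\log w=-A$. With $s_k=-\log\delta_k$, Guillemin's conditions give
\begin{equation}\label{asym}
x=-\sum s_k\nu_k+O(1),\quad f=\sum c_ks_k+O(1),\quad \log w=-\sum s_k+O(1).
\end{equation}
Here and below, $O(1)$ and $C_u$ denote bounds that may depend on $u$.

Let $p\in\bar\Delta$ lie on exactly the facets $1,\dots,m$, where $m=0$ is allowed. Choose linear coordinates with $\nu_i=e_i$ for $i\le m$. On $Y=\C^m\times(\C/2\pi\sqrt{-1}\,\Z)^{n-m}$, put
$$x_i=\log|z_i|^2\quad(i\le m),\qquad x_i=z_i+\bar z_i\quad(i>m).$$
Then $\vp=f-p\cdot x$ extends to a smooth, torus invariant, strictly plurisubharmonic function on $Y$. On invariant functions $\mc P=\vp^{i\bar j}\partial_i\partial_{\bar j}$, and
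\begin{equation}\label{system}
\det(\vp_{i\bar j})=e^F,\qquad \mc PF=-A(\xi),\qquad F=\log w-\sum_{i\le m}x_i .
\end{equation}

Conversely, by Whitney's theorem on even functions, such a $\vp$ is a smooth function of $\rho_i=|z_i|^2$ $(i\le m)$ and $x_i$ $(i>m)$. We have $\delta_i=\rho_i\vp_{\rho_i}$ for $i\le m$, where $\vp_{\rho_i}$ is an average of $\vp_{i\bar i}$, and $\xi_i-p_i=\vp_{x_i}$ for $i>m$. This change of variables has Jacobian $e^F$, and
\begin{equation}\label{back}
\begin{gathered}
u-\sum_{i\le m}\delta_i\log\delta_i=\sum_{i>m}(\xi_i-p_i)x_i-\vp-\sum_{i\le m}\delta_i\log\vp_{\rho_i},\\
\delta_1\cdots\delta_m\det(u_{ij})=e^{-F}\vp_{\rho_1}\cdots\vp_{\rho_m}.
\end{gathered}
\end{equation}
So bounds for the derivatives of $\vp$ and for $(\vp^{i\bar j})$ yield Guillemin's conditions, with estimates.

\section{Estimates of the Determinant}\label{S3}

Fix a polytope $\Delta$, simple or not. In this section and the next, $\Delta'$ is a simple polytope with the same normals $\nu_k$ and with constants close to the $c_k$. We allow $\Delta'=\Delta$ if $\Delta$ is simple. The symbols $\delta_k,c_k,v$ now refer to $\Delta'$. We assume that $(\Delta',A)$ satisfies \eqref{stab} and that $u\in\mc S$ is a normalized solution on $\Delta'$. The positive constants $C,c$ are independent of $\Delta'$ and $u$. In this section they depend on $A$ only through $\max|A|$.

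By \eqref{parts}, $\|u\|_b\le n\mu(\Delta')/\lambda$. On any segment, the total variation of a nonnegative convex function is at most the sum of its end values. Therefore
\begin{equation}\label{moment}
\int_{\R^n}|x|\,w\,dx=\int_{\Delta'}|\nabla u|\,d\mu\le C.
\end{equation}
We also use Donaldson's bound $w\le C$, where $C$ depends only on $n$, $\max|A|$ and the diameter; see \cite[Theorem 5]{D2} or \cite[Lemma 3.1]{CHLS}.

\begin{lemma}\label{decay}
Let $a=(3\max|\nu_k|)^{-1}$. Then $w\le Ce^{-a|x|}$. Consequently, $\|u\|_{C^\alpha(\bar\Delta')}\le C$ for each $\alpha<1$, and $h-C\le f\le h$, where $h(x)=\max_{\xi\in\bar\Delta'}\xi\cdot x$.
\end{lemma}

\begin{proof}
Set $G=\log w+2a\sqrt{1+|x|^2}$. Then $\mc PG\ge-C$, and $G+a|x|$ is bounded above by \eqref{asym}. So $G-q\cdot x$ attains its maximum whenever $|q|<a$. Let $\Gamma$ be the set of all these maximum points.

On $\Gamma$ we have $D^2G\le0$, hence $\det(-D^2G)\le Cw$ by the arithmetic-geometric mean inequality. Since $\nabla G(\Gamma)=B_a(0)$, the area formula gives $\int_\Gamma w\,dx\ge c$. By \eqref{moment}, $\Gamma$ must contain a point $y$ with $|y|\le C$. Then
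$$G(x)\le G(y)+a|x-y|\le C+a|x|,$$
which is the first assertion. It bounds $\nabla u$ in every $L^q(\Delta')$, so Morrey's inequality gives the second. The third follows from $0\le u\le C$.
\end{proof}

\begin{lemma}\label{barrier}
Let $\kappa=\pm1$, $\Lambda\ge0$ and $q\in\R^n$ satisfy $\kappa+\Lambda\delta_k(q)\ge0$ for all $k$. Then
$$G:=\kappa\log w+\Lambda(q\cdot x-f)\le C,$$
where $C$ also depends on bounds for $\Lambda$ and $|q|$.
\end{lemma}

\begin{proof}
By \eqref{asym}, $G=-\sum s_k(\kappa+\Lambda\delta_k(q))+O(1)$ is bounded above. Also $\mc PG\ge-C$.

Let $\chi=\theta^{-1}\log\sum_pe^{\theta p\cdot x}$, summed over the vertices of $\Delta'$. Its Hessian is $\theta$ times the covariance of a probability distribution on the vertices, whose weights are at least $ce^{-C\theta|x|}$. We can therefore fix $\theta>0$ so that $\det D^2\chi\ge ce^{-a|x|/2}$. By Lemma \ref{decay}, $|\chi-f|\le C$.

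For $0<\tau\le1$, the function $G+\chi-(1+\tau)f$ has a maximum point $y$. There $\mc P\chi\le C$, so $\det D^2\chi\le Cw$ and
$$ce^{-a|y|/2}\le w(y)\le Ce^{-a|y|}.$$
Hence $|y|\le C$ and $|\log w(y)|\le C$. It follows that $G\le C+\tau f$ everywhere. Now let $\tau\to0$.
\end{proof}

Fix a simple point of $\bar\Delta$ lying on exactly the facets $1,\dots,m$. Let $p\in\bar\Delta'$ be a nearby point on the same facets of $\Delta'$, so that $\delta_k(p)\ge c$ for $k>m$. Use the chart $Y$ at $p$, and set
$$g=\sum_{i\le m}\log(1+|z_i|^2)+\sum_{i>m}\log(2\cosh x_i).$$
This is a proper function on $Y$, and $e^{-2g}I\le(g_{i\bar j})\le I$.

\begin{lemma}\label{chart}
On $Y$ we have $cg-C\le\vp\le Cg$ and $|F|\le C(1+g)$. There is $\ve_0>0$, independent of $\Delta'$ and $u$, such that $g\le C$ at the points where $|\xi-p|\le\ve_0$.
\end{lemma}

\begin{proof}
Up to a bounded function, $g$ is the support function of the box $[0,1]^m\times[-1,1]^{n-m}$. The polytope $\bar\Delta'-p$ lies between two fixed multiples of this box. So Lemma \ref{decay} gives the bounds for $\vp$.

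Next apply Lemma \ref{barrier} with $\Lambda$ large and $q=p-\kappa\Lambda^{-1}(e_1+\dots+e_m)$. The conclusion reads $\kappa F\le\Lambda\vp+C$, for both signs of $\kappa$.

Finally, if $|\xi-p|\le\ve_0$, then $0\le u=(\xi-p)\cdot x-\vp\le(\ve_0-c)g+C$.
\end{proof}

\section{Estimates of the Hessian}\label{S4}

We continue in the chart $Y$, with its flat volume form. Write $\square=\sum\partial_i\partial_{\bar i}$, $T=\square\vp$ and $T^*=\sum\vp^{i\bar i}$. Norms with the subscript $\vp$ are taken in the metric $(\vp_{i\bar j})$. We use the Aubin--Yau inequality $\mc P\log T\ge\square F/T$, and the elementary inequalities $T\le e^F(T^*)^{n-1}$ and $T^*\le ne^{-F}T^{n-1}$.

The next two proofs follow computations in \cite{CC}. An exhausting weight, as in Tsuji's trick, takes the place of compactness.

\begin{lemma}\label{Lq}
For every $q\ge2$ and every compact $Y_0\subset Y$, we have $\int_{Y_0}(T+T^*)^q\le C$.
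\end{lemma}

\begin{proof}
If $n=1$, then $T=e^F$. So let $n\ge2$. We first record a qualitative bound. We have
$$T=\sum_{i\le m}e^{-x_i}u^{ii}+\sum_{i>m}u^{ii},\qquad u^{ii}\le C_u\delta_i\quad(i\le m).$$
By \eqref{asym}, $\vp=\sum_{k>m}\delta_k(p)s_k+O(1)$, and $\log(e^{-x_i}\delta_i)=\sum_{k>m}s_k\nu_k\cdot e_i+O(1)$ for $i\le m$. Hence $T\le C_ue^{Cg}$.

Fix $\theta>0$ so small that $\psi=\vp-\theta g\ge\theta g-C$. With $\Lambda$ to be chosen, set
$$B=(q+1)(F+\Lambda\psi),\qquad U=e^{-B}T,\qquad E=F-B.$$
By Lemma \ref{chart}, we can fix $\Lambda$ so large that $U\le C_u$ and $B\ge F+2(n-1)g-C$. The second inequality gives $e^{-2g}T^*\ge cU^\gamma$, with $\gamma=1/(n-1)$. Since $\mc P\psi\le n-\theta e^{-2g}T^*$, we obtain
$$\mc P\log U\ge\frac{\square F}{T}-C+cU^\gamma .$$
Also $E=-qF-(q+1)\Lambda\psi$ and $\square\psi\le T$, so $-\square F\le q^{-1}\square E+2\Lambda T$. Thus
\begin{equation}\label{ineqU}
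cU^\gamma\le C+\mc P\log U+\frac{\square E}{qT}.
\end{equation}

Let $\eta=\eta_R(\vp)$ be a cutoff function equal to $1$ for $\vp\le R$ and to $0$ for $\vp\ge2R$, with $|\eta_R'|\le2/R$. Put
$$I=\int\eta^2U^{q-2}|\nabla U|_\vp^2e^F,\qquad J=\int U^q|\nabla\eta|_\vp^2e^F.$$
The volume $\int_Ye^F$ is a fixed multiple of $\mu(\Delta')$. With $Z(t)=\int_t^\infty(\eta_R')^2\le4/R$, integration by parts and $\mc P\vp=n$ give
$$\int|\nabla\eta|_\vp^2e^F=n\int Z(\vp)e^F\le C/R.$$
So $J\to0$ as $R\to\infty$.

Multiply \eqref{ineqU} by $\eta^2U^qe^F$ and integrate. First,
$$\int\eta^2U^q(\mc P\log U)e^F\le-qI+2\sqrt{IJ}.$$
For the last term, use $e^F/T=e^E/U$ and $|\cdot|^2\le T|\cdot|^2_\vp$. Integrating by parts in the flat metric and completing the square in $\nabla E$, we get
$$\int\eta^2U^{q-1}e^E\,\square E\le\frac14\int U^{q-3}e^E\big|(q-1)\eta\nabla U+2U\nabla\eta\big|^2\le\frac{q^2}2I+2J.$$
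These two terms therefore contribute at most $4J/q$ in total. Letting $R\to\infty$, we find $\int U^{q+\gamma}e^F\le C\int U^qe^F$. H\"older's inequality gives $\int U^qe^F\le C$. Since $q$ is arbitrary and $|F|+|B|\le C$ on $Y_0$, the lemma follows.
\end{proof}

\begin{lemma}\label{smooth}
On every compact subset of $Y$, the function $T^*$ and the derivatives of $\vp$ of each order are uniformly bounded.
\end{lemma}

\begin{proof}
We work on a coordinate ball of radius $2$, where $|F|\le C$. Let $Q=e^{F/2}|\nabla F|^2_\vp$. The Ricci tensor of $(\vp_{i\bar j})$ is $-F_{i\bar j}$. In Bochner's formula for $\mc PQ$, it cancels against a cross term produced by the factor $e^{F/2}$. The result is
$$e^{-F/2}\mc PQ=\big|F_{,ij}+\tfrac12F_iF_j\big|^2_\vp+|F_{i\bar j}|_\vp^2-2\,{\rm Re}\langle\nabla F,\nabla A\rangle_\vp-\tfrac12A|\nabla F|_\vp^2 .$$
Here $|\nabla A|^2_\vp=f_{ij}A_{\xi_i}A_{\xi_j}\le CT$. Also $\mc PT\ge\square F\ge-T|F_{i\bar j}|_\vp$ and $T\ge c$. So $W=Q+T$ satisfies
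$$\mc PW\ge-CTW.$$
Multiplying $\mc PF=-A$ by $Fe^F$ times the square of a cutoff function, and using Lemma \ref{Lq}, we see that $\int W\le C$ on the unit ball.

Now argue as in \cite[Theorem 9.20]{GT}. Let $V=(1-|z|^2)^{8n}W$ on the unit ball. On the upper contact set of $V$ we have $|DV|\le V/(1-|z|)$, and hence
$$\mc PV\ge-C(T+T^*)(1-|z|^2)^{-2}V=-C(T+T^*)V^{1-\frac1{4n}}W^{\frac1{4n}}.$$
The determinant of the coefficients of $\mc P$ is bounded below. So Alexandrov's maximum principle in $\R^{2n}$ yields
$$(\sup V)^{\frac1{4n}}\le C\|T+T^*\|_{L^{4n}}\|W\|_{L^1}^{\frac1{4n}}\le C .$$

Thus $T$, $T^*$ and $|\nabla F|$ are locally bounded. For the complex Monge--Amp\`ere equation, bounds for $|\vp|$, $\square\vp$ and a H\"older norm of $F$ imply an interior $C^{2,\beta}$ bound for some $\beta>0$ \cite{Wa}. Since $\xi$ depends only on $z$ and the first derivatives of $\vp$, Schauder estimates applied alternately to the two equations in \eqref{system} bound all higher derivatives.
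\end{proof}

By \eqref{back} and Lemma \ref{chart}, we have proved the following. \emph{Each simple point of $\bar\Delta$ has a neighborhood $\Omega$ such that \eqref{est} holds on $\Omega\cap\bar\Delta'$, uniformly for $\Delta'$ close to $\Delta$.}

\section{Proof of the Main Theorem}\label{S5}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: Necessity and uniqueness.} If a variational solution exists, Lemma \ref{crit} gives uniform $K$-stability. If $u$ and $\tilde u$ are two variational solutions, then \eqref{var} gives
$$\int_\Delta(u^{ij}\tilde u_{ij}+\tilde u^{ij}u_{ij})\,d\mu\le2n\mu(\Delta).$$
The integrand is at least $2n$, with equality only where the Hessians agree. So $u-\tilde u$ is affine.

\emph{Step 2: Simple polytopes.} We use the continuity method of \cite{D3}; see also \cite{Le} for irrational polytopes. The function $v$ lies in $\mc S$ and solves \eqref{abreu} for some $A_0\in C^\infty(\bar\Delta)$. By Step 1, $(\Delta,A_0)$ is uniformly $K$-stable. So is $(\Delta,A_t)$ for $A_t=tA+(1-t)A_0$, with $\lambda$ independent of $t\in[0,1]$. By Sections \ref{S3} and \ref{S4}, the set of $t$ admitting a solution in $\mc S$ is closed.

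For openness, let $u$ be a solution at $t_0$. The charts $Y$ at the vertices cover $\bar\Delta$ and are related by local holomorphic isometries. Let $\mc E^{l,\alpha}$ be the Banach space of functions on $\bar\Delta$ that are locally $C^{l,\alpha}$ in these charts, normed by means of a finite cover. For small $\psi\in\mc E^{4,\alpha}$, put $\tilde f=f+\psi\circ\nabla f$. For affine $\ell$, consider
$$-\tilde f^{ij}\big(\log\det D^2\tilde f\big)_{ij}-(A_t+\ell)(\nabla\tilde f)\in\mc E^{0,\alpha}.$$
Its derivative in $\psi$ at $(\psi,\ell,t)=(0,0,t_0)$ is $-(u^{ia}\psi_{ab}u^{bj})_{ij}$, written in the variables $\xi$. In each chart, this is the negative of the Lichnerowicz operator, which is elliptic. It is self-adjoint for $d\mu$, and its kernel consists of the affine functions.

Local elliptic theory and an invariant partition of unity give the Fredholm alternative, as on a compact manifold. So the image is the orthogonal complement of the affine functions. By the implicit function theorem, elliptic regularity and \eqref{back}, for $t$ near $t_0$ there is a solution in $\mc S$ with right-hand side $-(A_t+\ell)$. Both $\mc L_{A_t+\ell}$ and $\mc L_{A_t}$ vanish on affine functions, so $\ell=0$. This proves openness, and hence the theorem for simple $\Delta$.

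\emph{Step 3: General polytopes.} Decreasing the $c_k$ generically, we obtain simple polytopes $\Delta_j\subset\Delta$ converging to $\Delta$. There are affine functions $\ell_j\to0$ such that the functional $\mc L_j$ of $(\Delta_j,A+\ell_j)$ vanishes on affine functions. By Lemma \ref{open} and Step 2, for large $j$ there are normalized solutions $u^{(j)}$ on $\Delta_j$. They obey the estimates of Sections \ref{S3} and \ref{S4} uniformly.

A subsequence converges to a function $u$ satisfying \eqref{est}. The convergence is smooth in the interior and, by the H\"older bound, uniform up to the boundary. Hence
$$\mc L_A(u)=\lim\mc L_j(u^{(j)})=n\mu(\Delta).$$
Fatou's lemma applied to \eqref{parts} gives the inequality in \eqref{var} for convex $\phi\in C^\infty(\bar\Delta)$. Dilation and Fatou's lemma extend it to $\mc C$.
\end{proof}

\section{A $K$-stable Polytope without Solutions}\label{S6}

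In this section we prove parts (1) and (2) of Theorem \ref{counter}. We write points of $\R^3$ as $(t,y_1,y_2)$ and take $A=9/4$.

We begin with a model, the tetrahedron $|y_1|<1+t$, $|y_2|<1-t$. For $2/3<t_1<t_2<1$, set
$$\beta(t)=\tfrac1{10}\ \text{ if }t_1<|t|<t_2,\qquad \beta(t)=1\ \text{ otherwise}.$$
The boundary measure is $\beta\,dt\,dy_2$ on the facets $|y_1|=1+t$, and $\beta\,dt\,dy_1$ on the other two. In the model we take $(t_1,t_2)=(25/36,35/36)$.

Given $\phi$, let $M(t)$ be its mean over the rectangular slice at height $t$. Let $M+N_i$ be its mean over the two sides of the slice on which $|y_i|$ is largest. Put $N=(1-t)N_1+(1+t)N_2$. Then
$$\mc L_A(\phi)=4\int_{-1}^1\Big[\big(2\beta-\tfrac94(1-t^2)\big)M+\beta N\Big]dt .$$
Parametrize the slices by $y=((1+t)\eta_1,(1-t)\eta_2)$, with $\eta\in[-1,1]^2$. Then $M''$ is the mean of $D^2\phi(Z,Z)$ for $Z=(1,\eta_1,-\eta_2)$, and $N_i$ is the mean of $\frac12(1-\eta_i^2)\partial^2_{\eta_i}\phi$. Both are nonnegative for convex $\phi$.

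Now set
$$\Theta(t)=\frac3{16}\Big(t^2-\frac13\Big)^2-2\int_0^{|t|}(|t|-s)(1-\beta(s))\,ds .$$
Then $\Theta''=2\beta-\frac94(1-t^2)$. On $[0,1]$, the function $1-\beta$ has mass $1/4$ and barycenter $5/6$. It follows that $\Theta(\pm1)=\Theta'(\pm1)=0$, and so
\begin{equation}\label{model}
\mc L_A(\phi)=4\int_{-1}^1(\Theta M''+\beta N)\,dt .
\end{equation}

We claim that $\Theta>0$ on $(-1,1)$ except at $\pm1/\sqrt3$. This is clear for $|t|\le t_1$. On $[t_2,1)$ we have $\Theta''>0$, so $\Theta>0>\Theta'$. On $[t_1,t_2]$ the function $\Theta'$ is convex, with $\Theta'(t_1)>0>\Theta'(t_2)$. So $\Theta$ first increases and then decreases there, and stays positive.

Next we separate the two caps $|t|>3/5$ from the middle part, which contains the roots. Choose a smooth function $\zeta:[3/5,1]\to[0,1]$ that vanishes only at $3/5$, has $\zeta'(3/5)>0$, and equals $1$ near $[2/3,1]$. Set $\zeta=0$ below $3/5$. Let $\mathsf G$ be the group generated by the involutions $(t,-y_1,-y_2)$ and $(-t,y_2,y_1)$.

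Call a polytope $P$ with a boundary measure \emph{admissible} if it is $\mathsf G$-invariant and coincides with the model, measure included, for $|t|\le2/3$. For such $P$, define
$$\mc L^+_P(\phi)=\int_{\partial P\cap\{t>3/5\}}\phi\,d\sigma+4(\zeta\Theta)'(\tfrac35)M(\tfrac35)-\int_{P\cap\{t>3/5\}}A^+\phi\,d\mu .$$
Here $A^+=(2-(\zeta\Theta)'')/(1-t^2)$ for $t\le2/3$, and $A^+=9/4$ for $t\ge2/3$. This is a functional of the kind considered in Lemmas \ref{crit} and \ref{open}, on the cap $P\cap\{t>3/5\}$ with base point $(4/5,0,0)$. Define $\mc L_P^-$ by symmetry.

For the model, $\mc L^+_P(\phi)=4\int_{3/5}^1(\zeta\Theta M''+\beta N)\,dt$. This is uniformly $K$-stable by Lemma \ref{crit}.

\begin{lemma}\label{null}
Let $P$ be admissible and let $\mc L_P^+$ be uniformly $K$-stable. Then $\mc L_A(\phi)\ge0$ for all continuous convex $\phi$ on $\bar P$. Equality holds exactly when
\begin{equation}\label{nullform}
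\phi=\text{affine}+b_+\big(t-\tfrac1{\sqrt3}\big)_++b_-\big(-t-\tfrac1{\sqrt3}\big)_+,\qquad b_\pm\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The functional $\mc L_A-\mc L_P^+-\mc L_P^-$ involves only the slab $|t|\le2/3$, so it is the same as for the model. By \eqref{model},
$$\mc L_A(\phi)=\mc L_P^+(\phi)+\mc L_P^-(\phi)+4\int\big(1-\zeta(|t|)\big)\Theta M''+4\int_{-3/5}^{3/5}N\,dt ,$$
where $M''$ is understood as a measure. All four terms are nonnegative, and they vanish on the functions \eqref{nullform}.

Conversely, suppose they vanish. Then $\phi$ is affine on each cap, and on each slice it is affine in $y_1$ and in $y_2$ separately. A nonnegative Hessian with a zero diagonal entry has a zero row. So $\phi=M(t)+b\cdot y$ in the slab, with $b$ constant. Finally, near $[-3/5,3/5]$ the measure $M''$ is supported at $\pm1/\sqrt3$.
\end{proof}

For admissible $P$, put $\Phi(P)=(\mc L_P^+(1),\mc L_P^+(t))$. By symmetry, $\mc L_P^+$ vanishes on affine functions if and only if $\Phi(P)=0$. Moreover, $\Phi(P)$ is the difference between the values of
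$$\int_{\partial P\cap\{t>2/3\}}t^i\,d\sigma-\frac94\int_{P\cap\{t>2/3\}}t^i\,d\mu\qquad(i=0,1)$$
for $P$ and for the model. So it is rational when the data of $P$ are rational. To solve $\Phi=0$ in rational numbers, we use an identity of Liouville from Waring's problem. Let
$$g_0(\ve)=-\ve^2+\tfrac38\ve^3,\qquad g_1(\ve)=\tfrac16\ve^3-\tfrac3{32}\ve^4 .$$

\begin{lemma}\label{waring}
For every rational $c\in(0,1/2)$, there is a nonempty open set $O_c\subset\R^2$ each of whose rational points equals $\sum_{j=1}^{192}(g_0(\ve_j),g_1(\ve_j))$ for some rational $\ve_j\in(0,2c)$.
\end{lemma}

\begin{proof}
By Lagrange's theorem, a positive rational $s$ is a sum $r_1^2+\dots+r_4^2$ of rational squares. The $24$ numbers $d=\pm r_i\pm r_j$, $i<j$, satisfy $|d|\le\sqrt{2s}$ and
$$\sum d=\sum d^3=0,\qquad\sum d^2=12s,\qquad\sum d^4=12s^2.$$

Let $X_1,X_2$ be rational, with $0<X_1<c^2$ and $X_1^2/8<X_2<5X_1^2/32$. Write $\frac12(X_2-X_1^2/8)=a_1^2+\dots+a_4^2$ with $a_i$ rational. The eight numbers $s=X_1/8\pm a_i$ lie in $(0,X_1/4)$, their sum is $X_1$, and the sum of their squares is $X_2$. They give $192$ numbers $\ve_j=c+d\in(0,2c)$. For any polynomial $g$ of degree at most four,
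$$\sum g(\ve_j)=192\,g(c)+6g''(c)X_1+\tfrac12g''''X_2 .$$
Since $g_0''(c)\ne0$, $g_0''''=0$ and $g_1''''\ne0$, the resulting map from $(X_1,X_2)$ to $\R^2$ is a rational affine isomorphism. Let $O_c$ be the image of the open region above.
\end{proof}

\begin{lemma}\label{delzant}
For a suitable integer $k$, there is an admissible polytope $P$ with rational vertices such that $\mc L_P^+$ is uniformly $K$-stable, $P$ is Delzant for the lattice of normals $k^{-1}\Z\times\Z^2$, and its boundary measure is given by the primitive normals.
\end{lemma}

\begin{proof}
\emph{Step 1: Realizing the density $\beta$.} Let $\ell$ be the concave piecewise linear function with $\ell(0)=1$, with breaks at $-t_2,-t_1,t_1,t_2$, and with successive slopes
$$1+\tfrac1k,\qquad1+\tfrac1{10k},\qquad1,\qquad1-\tfrac1{10k},\qquad1-\tfrac1k.$$
Let $P_k(t_1,t_2)=\{|y_1|<\ell(t),\ |y_2|<\ell(-t)\}$. The primitive normals of the facets $|y_1|=\ell(t)$ are $(\ell',\pm1,0)$ where $\beta=1$, and $(10\ell',\pm10,0)$ where $\beta=1/10$. So the measure on these facets is exactly $\beta\,dt\,dy_2$. The other facets are symmetric, and $P_k$ is admissible.

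The map $\Phi(P_k(t_1,t_2))$ extends smoothly in $(t_1,t_2,1/k)$ to $1/k=0$. There it equals
$$\text{const}-\frac{36}5\Big(t_2-t_1,\ \frac{t_2^2-t_1^2}2\Big),$$
which has a nondegenerate zero at $(25/36,35/36)$. So for large $k$ it has a nondegenerate real zero $\mathbf t^0$ close to this point. By Lemma \ref{open}, the cap functional of $P_k(\mathbf t^0)$ is uniformly $K$-stable for large $k$. We fix such a $k$.

\emph{Step 2: Resolution.} The normal fan of $P_k(\mathbf t)$ is independent of $\mathbf t=(t_1,t_2)$ near $\mathbf t^0$. The faces meeting the slab $|t|\le2/3$ are four facets and four edges. Their cones are smooth, because $(1,\pm1,0)$, $(-1,0,\pm1)$ and $(k^{-1},0,0)$ form a lattice basis for each choice of signs.

We modify the toric variety of this fan in three stages. First, truncate the top and bottom edges by horizontal planes. Second, apply functorial resolution of singularities \cite{Ko}. This is projective, equivariant for the torus and for $\mathsf G$, and an isomorphism over the smooth locus. Third, blow up all vertices of the top and bottom facets repeatedly, until each of these facets has at least $384$ vertices.

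The composite is a projective toric morphism from a smooth variety. It carries an effective $\mathsf G$-invariant exceptional toric $\mathbb Q$-divisor $E$ with $-E$ relatively ample. Subtract $\tau E$ from the pulled back class of $P_k(\mathbf t)$. For small $\tau>0$, this gives a Delzant polytope $P(\mathbf t,\tau)$. It is obtained from $P_k(\mathbf t)$ by cutting off $O(\tau)$-neighborhoods of faces disjoint from the slab, so it is admissible.

The vertices of $P(\mathbf t,\tau)$ are affine in $(\mathbf t,\tau)$ with rational coefficients. Hence $\Phi(P(\mathbf t,\tau))$ is a polynomial, and it equals $\Phi(P_k(\mathbf t))$ at $\tau=0$. For small rational $\tau$, it therefore has a nondegenerate zero in $\mathbf t$ close to $\mathbf t^0$.

\emph{Step 3: A rational zero.} Let the top facet be $t=t_*$. Cut off one of its vertices by the simplex spanned by $\ve$ times the three primitive edge vectors. Two of these vectors are horizontal, and the third has $t$-component $-k$. In lattice units, the cut removes volume $\ve^3/6$ and three triangles of area $\ve^2/2$, and it adds one triangle of area $\ve^2/2$. Our measures are $k$ times the lattice measures. Computing barycenters, we find that $\mc L^+(1)$ changes by $kg_0(\ve)$ and $\mc L^+(t-t_*)$ changes by $k^2g_1(\ve)$.

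Choose $192$ pairs of opposite vertices of the top facet. Cut the $j$-th pair, and its image on the bottom facet, with size $\ve_j\in(0,2c)$, where $c$ is small and rational. The new polytope $P$ is Delzant and admissible. With $o_i=\sum_jg_i(\ve_j)$,
\begin{equation}\label{final}
\Phi(P)=\Phi(P(\mathbf t,\tau))+2k\,(o_0,\ t_*o_0+ko_1).
\end{equation}

Take any $o\in O_c$. Since $o=O(c^2)$, the implicit function theorem gives a real $\mathbf t$ at which the right side of \eqref{final} vanishes. Replace $\mathbf t$ by a very close rational point, and solve the same linear equations for $o$. The new $o$ is rational and still lies in $O_c$. Lemma \ref{waring} then provides rational $\ve_j$ with $\Phi(P)=0$.

Finally, let $\tau\to0$ and $c=c(\tau)\to0$. The caps of these polytopes converge to that of $P_k(\mathbf t^0)$. The boundary measures converge weakly, since the new facets have area tending to zero. Only a fixed finite set of normals occurs, so the densities are uniformly bounded above and below. By Lemma \ref{open}, $\mc L_P^+$ is uniformly K-stable for small $\tau$ and $c$.
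\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}, parts (1) and (2)]
Take $P$ from Lemma \ref{delzant} and apply Lemma \ref{null}. For $n>3$, use $P\times(0,1)^{n-3}$ with the constant $\frac94+2(n-3)$. Its functional is the sum of the averages of the functionals of the factors, each of which is nonnegative. So a convex function on which it vanishes is affine in each new variable, and hence is again of the form \eqref{nullform}.

Rescale $t$ by $k$ to obtain the standard lattice, and dilate to obtain a lattice polytope $\Delta$. The creases in \eqref{nullform} remain irrational. Therefore:
\begin{equation}\label{property}
\parbox{0.85\textwidth}{$\mc L_A\ge0$ on continuous convex functions. Those on which it vanishes are piecewise linear, and the rational ones among them are affine.}
\end{equation}
So $(\Delta,A)$ is $K$-stable. It is not uniformly $K$-stable, because $\mc L_A$ vanishes on a convex function that is not affine.

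By Theorem \ref{main}, \eqref{abreu} has no solution in $\mc S$. By Calabi's theorem \cite{Ca}, a cscK metric in $c_1(L)$ would be torus invariant after an automorphism, and it would give such a solution.
\end{proof}

\section{Arbitrary Test Configurations}\label{S7}

We deduce part (3) of Theorem \ref{counter} from \eqref{property}. Recall that $K$-polystability means that the Donaldson--Futaki invariant is nonnegative and vanishes only for product configurations, that is, those with central fiber isomorphic to $(X,L)$. Initial filtrations were used for this purpose by Codogni and Stoppa \cite{CS} and by J. Liu \cite{JL}.

\begin{proof}[Proof of Theorem \ref{counter}, part (3)]
Let $R=\bigoplus R_m$ be the section ring of $(X,L)$. The space $R_m$ has a monomial basis indexed by $\Delta_m=m\bar\Delta\cap\Z^n$. A normal ample test configuration corresponds to an increasing multiplicative filtration $\mc F_jR_m$, $j\in\Z$, whose Rees algebra is a finitely generated normal domain \cite{BHJ}. Its central fiber is $X_0=\operatorname{Proj}B$, where
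$$B=\bigoplus B_{m,j},\qquad B_{m,j}=\mc F_jR_m/\mc F_{j-1}R_m.$$
Passing to a power of $L$, we may assume that $B$ and $R$ are generated in degree one and that $\Delta$ has a unimodular triangulation \cite{KKMS}. If
$$\sum_jj\dim B_{m,j}=b_0m^{n+1}+b_1m^n+O(m^{n-1}),$$
then the Donaldson--Futaki invariant is a positive multiple of $2b_1-Ab_0$.

\emph{Step 1: Semistability.} For $0\ne s\in R_m$, let $\nu(s)$ be its lexicographically smallest exponent. For $p\in\Delta_m$, set
$$i(m,p)=\min\{j:\ \nu(s)=p\text{ for some }s\in\mc F_jR_m\}.$$
This function is subadditive and $O(m)$, and it takes the value $j$ at exactly $\dim B_{m,j}$ points of $\Delta_m$. Let $\phi$ be the largest lower semicontinuous convex function with
$$e(m,p):=i(m,p)-m\phi(p/m)\ge0\quad\text{for all }m,p.$$
It is bounded on the polytope $\bar\Delta$, hence continuous. By \cite{BC,WN}, $b_0=\int\phi\,d\mu$. We also have
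\begin{equation}\label{EM}
\sum_{p\in\Delta_m}\phi(p/m)\ge m^n\int_\Delta\phi\,d\mu+\frac{m^{n-1}}2\int_{\partial\Delta}\phi\,d\sigma-o(m^{n-1}).
\end{equation}
Indeed, subdivide each simplex of the triangulation into $m^n$ simplices in the standard way. Then $\phi$ lies below its linear interpolant. The integral of the interpolant over one of the original simplices, times $m^n$, gives weight $1$ to the interior nodes, weight $1/2$ to the nodes interior to facets, and bounded weights to the remaining $O(m^{n-2})$ nodes. Summing gives \eqref{EM}. (See \cite{LSY} for the corresponding equality.)

Hence
$$0\le\sum_pe(m,p)\le\Big(b_1-\frac12\int_{\partial\Delta}\phi\,d\sigma\Big)m^n+o(m^n),$$
and so $2b_1-Ab_0\ge\mc L_A(\phi)\ge0$. From now on, assume $2b_1=Ab_0$. Then $\mc L_A(\phi)=0$ and $\sum_pe(m,p)=o(m^n)$.

\emph{Step 2: $\phi$ is affine and integral.} By \eqref{property}, $\phi$ is piecewise linear. Consider an open region where $\phi=\alpha\cdot\xi+\beta$, and fix $\ve>0$. Since $i(m,p)\in\Z$, the number $\alpha\cdot p+\beta m$ is within $\ve$ of an integer for all but $o(m^n)$ of the $p$ with $p/m$ in this region. Comparing neighboring $p$ gives $\alpha\in\Z^n$. Comparing consecutive $m$ then gives $\beta\in\Z$.

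So $\phi$ is rational, and by \eqref{property} it equals one function $\alpha\cdot\xi+\beta$ on all of $\bar\Delta$. In particular $e$ takes integer values. Call $p\in\Delta_m$ \emph{good} if $e(m,p)=0$. All but $o(m^n)$ points of $\Delta_m$ are good.

\emph{Step 3: A valuation on $B$.} All elements of $B$ in this step are nonzero and bihomogeneous. For $s\in B_{m,j}$, let $\bar\nu(s)$ be the largest value of $\nu$ on the representatives of $s$. Equivalently, $\bar\nu(s)=p$ when $s$ has a representative with $\nu=p$ and $i(m,p)=j$. On a subspace of $B_{m,j}$, the number of values of $\bar\nu$ equals the dimension. Also $\bar\nu(ss')\ge\bar\nu(s)+\bar\nu(s')$ whenever $ss'\ne0$.

Call $s$ good if $\bar\nu(s)$ is good. Since $e\ge0$, a product of good elements is nonzero and good, and $\bar\nu$ is additive on such products.

We claim that for every $s$ there is a good $g$ such that $gs$ is nonzero and good. The ring $B$ is the quotient of a normal domain by one element, so all its associated primes have dimension $n+1$. Hence $\dim sB_m\ge cm^n$ for large $m$. Choose one good element of degree $m$ for each good value. These span a subspace $V\subset B_m$ of codimension $o(m^n)$, whose nonzero bihomogeneous elements are all good. So $\bar\nu$ takes at least $cm^n/2$ values on $sV$, and one of them is good. This proves the claim.

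With $g$ as in the claim, define
$$\nu'(s)=\bar\nu(gs)-\bar\nu(g)\in\Z^n.$$
Multiplying by further good elements shows that $\nu'(s)$ is independent of $g$ and that finitely many $s$ admit a common $g$. It also shows that $ss'\ne0$ and $\nu'(ss')=\nu'(s)+\nu'(s')$.

The function $\nu'$ is a valuation with one-dimensional leaves. Indeed, for $s,s'\in B_{m,j}$, a common $g$ gives $\nu'(s+s')\ge\min(\nu'(s),\nu'(s'))$. If $\nu'(s)=\nu'(s')$, then for some constant $c$ either $s=cs'$ or $\bar\nu(g(s-cs'))>\bar\nu(gs)$. In the second case $\nu'(s-cs')>\nu'(s)$. Moreover, $j=\alpha\cdot\nu'(s)+\beta m$ on $B_{m,j}$, so different $j$ give different values. Thus $\nu'$ takes exactly $\dim B_m=\#\Delta_m$ values in degree $m$.

These values lie in $m\bar\Delta$. Otherwise $\nu'(s)=mq$ with $q\notin\bar\Delta$. In degree $2lm$, consider the good elements and the products $s^lg$ with $g$ good. Their values include all but $o(l^n)$ of the lattice points of
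$$2lm\big(\bar\Delta\cup\tfrac12(q+\bar\Delta)\big).$$
The union has larger volume than $\Delta$, so for large $l$ there are more than $\#\Delta_{2lm}$ values. This is a contradiction.

\emph{Step 4: Conclusion.} By Step 3, the values of $\nu'$ in degree $m$ are exactly $\Delta_m$. So the associated graded ring of $(B,\nu')$ is the semigroup algebra $R$. As $R$ is generated in degree one, $X$ is a flat limit of projective transforms of $X_0\subset\mathbb P^{\#\Delta_1-1}$; see \cite{An}. The test configuration exhibits $X_0$ as a flat limit of projective transforms of $X$ in the same space.

So the two $PGL$-orbits in the Hilbert scheme lie in each other's closures. Orbits are locally closed, hence they coincide. Therefore the polarized central fiber is isomorphic to $(X,L)$, and the test configuration is a product.
\end{proof}

\end{document}
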